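\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\f}{\varphi}
\newcommand{\hf}{\widehat\varphi}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\dist}{\operatorname{dist}}

\title{Growing disordered packings of hard spheres\\ up to the glass close packing density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}
{\bf
Replica theory predicts that disordered sphere packings in large dimension $d$ exist up to a packing fraction $(1+o(1))\,d\ln d\,2^{-d}$. The best known construction reaches one half of this value. We close this gap by growing the packing behind a flat front, in the presence of auxiliary particles whose soft attraction cancels the hard-core repulsion on average. We prove that the method reaches the packing fraction $(\ln d+2\ln\ln d-5/4)\,d\,2^{-d}$, in a time $\exp[(1/2+o(1))\,d\ln d]$. The packings are disordered in a strong sense: outside the hard core, their correlation functions are asymptotically those of an ideal gas, up to any order polynomial in $d$. We also prove that, to leading order, the liquid formula is a lower bound on the entropy of hard spheres in this whole range of densities.
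}

\tableofcontents

\section{Introduction}

How densely can equal spheres be packed in $\R^d$ without forming a crystal, and how long does it take to find such a packing? For large $d$ these questions belong both to geometry and to the mean-field theory of glasses. They also have a counterpart in random constraint satisfaction problems, where solutions typically exist well beyond the point at which known algorithms stop finding them.

We write the packing fraction as $\f=\hf\,d\,2^{-d}$. Three levels of density have been identified for disordered packings when $d\to\infty$:
\begin{enumerate}
\item The hard sphere liquid with local dynamics is arrested at $\hf\simeq4.807$~\cite{MKZ16}. Maimbourg, Sellitto, Semerjian and Zamponi~\cite{MSSZ18} optimized an additional soft potential and moved the arrest to $\hf\simeq6.966$. They concluded, by a non-rigorous argument, that exponentially many packings with $\hf\approx7$ can be generated in a time $\exp[\frac d2\ln d+O(d)]$.
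\item Campos, Jenssen, Michelen and Sahasrabudhe~\cite{CJMS23} proved that inserting spheres at random, in successive rounds, reaches $\hf=(\frac12-o(1))\ln d$. To our knowledge this is the densest disordered construction so far.
\item Parisi and Zamponi~\cite{PZ10} predicted that disordered packings exist up to the glass close packing (GCP) density $\hf_{\rm GCP}=(1+o(1))\ln d$, and not beyond.
\end{enumerate}
The possibility that packings of the third level need a much longer construction time was raised in~\cite{MSSZ18}, and the proof of their existence was left open in~\cite{CJMS23}. Here we prove that they exist, and that they can be generated in the time found in~\cite{MSSZ18}, at leading exponential order. Denser \emph{lattice} packings are known (Sec.~\ref{sec:rig}), and we do not improve on those.

The main idea can be explained heuristically. A sphere conflicts with every centre lying in a ball of twice its radius, and at packing fraction $\f$ such a ball holds $d\hf$ centres on average. If space is filled everywhere at once, a trial position is therefore free with probability about $e^{-d\hf}$. The free positions form small voids, each occupying a fraction of order $(\hf\sqrt d)^{-d}$ of the ball. Voids run out when these two numbers are comparable, that is at $\hf\approx\frac12\ln d$. Suppose instead that the spheres are placed in order of increasing height. Each new sphere then has to avoid only the centres in the \emph{lower half} of its ball, although the material behind the front already has its final density. The probability becomes $e^{-d\hf/2}$, and voids last until $\hf\approx\ln d+2\ln\ln d$.

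To turn this into a proof one must control probabilities as small as $d^{-d/2}$ during the whole growth. We do so by designing an interaction, in the spirit of~\cite{MSSZ18}. We add auxiliary particles that exert a weak square-well attraction, tuned so that the Mayer function vanishes when averaged over the two species. The correlation functions can then be computed almost exactly. The auxiliary particles are erased at the end.

Sec.~\ref{sec:review} reviews earlier work. Sec.~\ref{sec:setup} defines the growth process and derives two exact identities for it. Sec.~\ref{sec:results} states and proves our results, which are discussed in Sec.~\ref{sec:discussion}. The appendices contain the implementation and the geometric estimates.

\section{Review of previous results}
\label{sec:review}

\subsection{Rigorous results}
\label{sec:rig}

The densest packings known for large $d$ are lattices. Venkatesh~\cite{Ve13} obtained $\hf$ of order $\ln\ln d$ in a sparse set of dimensions, and Moustrou~\cite{Mo17} made this effective in a time $\exp(1.5\,d\ln d)$. Klartag~\cite{Kl25} then proved the bound $\f\ge c\,d^2\,2^{-d}$. A further factor $\ln\ln d$ was gained in~\cite{AGZ26} along a sequence of dimensions, and in~\cite{GGS26} in all large dimensions.

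For the hard sphere model, Jenssen, Joos and Perkins~\cite{JJP19} showed that the excess entropy per particle obeys $s^{\rm ex}\ge-(1+o(1))\,2^d\f$ at $\hf\simeq\ln(2/\sqrt3)$. The construction of~\cite{CJMS23} discretizes space with a Poisson process and removes pairs of points that are too close. It then finds an independent set of relative size $(1-o(1))\ln\Delta/\Delta$ in the resulting overlap graph, of degree $\Delta$, using only that degrees and codegrees are bounded. Its authors observe that a factor two in this graph theorem would give $\hf_{\rm GCP}$, and they relate this factor to a major open problem in Ramsey theory. On random regular graphs the same factor is out of reach of local algorithms~\cite{RV17}. We leave the graph problem untouched and use the geometry of $\R^d$ instead.

Our interaction is a continuum relative of a process of Martinsson~\cite{Ma25}. There the vertices of a triangle-free graph are visited in a fixed order, and the weights of the later neighbours are updated so as to be martingales. The outcome depends only on the number of \emph{earlier} neighbours of a vertex. Capped weights are used in~\cite{BFSSZ26}, and products of weights in~\cite{Dh26}. The sharp constant for graphs of girth at least five is obtained in~\cite{ADN26}. These theorems do not cover overlap graphs of spheres, which contain many triangles and other short cycles.

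\subsection{Physics results}

For $d\to\infty$ the excess entropy of the liquid is given by the second virial term~\cite{FRW85},
\begin{equation}\label{eq:liq}
s^{\rm ex}_{\rm liq}(\f)=-\frac{2^d\f}{2}\ .
\end{equation}
In replica theory the liquid ends at an ideal glass transition, which coincides at leading order with $\hf_{\rm GCP}$~\cite{PZ10}. Ikeda and Zamponi~\cite{IZ26} recently included particle hopping in this theory. They find a dynamical transition at $\hf=\frac12\ln d$, the density of~\cite{CJMS23}, and conjecture that insertion--deletion dynamics is arrested there. Torquato and Stillinger~\cite{TS06} proposed that in disordered packings all correlations not imposed by constraints vanish for large $d$. We use a quantitative form of this property as our criterion of disorder.

Growth from a surface is an old way of building amorphous packings~\cite{Be72}, and vapour deposition produces unusually stable glasses~\cite{Sw07}. In coding theory and in random constraint satisfaction, a front travelling through a ``spatially coupled'' system is known to improve algorithmic thresholds~\cite{KRU11,AHMU16}. In our problem Euclidean space supplies the coupling by itself.

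\section{Setup of the problem}
\label{sec:setup}

\subsection{Definitions}

Spheres have unit diameter, so a packing is a set of points at mutual distances at least $1$. All volumes $|A|$ and integrals are measured in units of the volume of the ball of unit \emph{radius}. The number density of a packing is then $2^d\f=d\hf$.

The $k$-point function $\rho^{(k)}(x_1,\dots,x_k)$ of a random packing is the density of the expected number of ordered $k$-tuples of distinct centres. For a translation-invariant packing we set $g_k=\rho^{(k)}/(\rho^{(1)})^k$. Let $P_N$ be the probability that $N$ independent uniform points, in a cube of volume $N/(2^d\f)$, form a packing. The excess entropy is
\[
s^{\rm ex}(\f)=\liminf_{N\to\infty}\frac1N\ln P_N\ .
\]

We fix an integer $b\ge1$, and we shall control correlations up to order $d^b$. Throughout, $d$ is sufficiently large in terms of $b$, and constants in $O(\cdot)$ depend only on $b$. Our target density is
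\begin{equation}
\hf_*=\ln d+2\ln\ln d-\frac54\ .
\end{equation}

The growth takes place in a slab $\Omega=[0,L]\times(\R^{d-1}/\Gamma)$ of the cylinder $\R\times(\R^{d-1}/\Gamma)$, where $\Gamma$ is a lattice of periods. We assume that
\begin{equation}\label{eq:slab}
L\ge d^{b+2}\ ,\qquad \ln|\Omega|=O(d\ln d)\ ,\qquad \|\gamma\|>4\ \text{ for all }\gamma\in\Gamma\setminus\{0\}\ .
\end{equation}
The first coordinate $h(x)$ is called the height, and
\[
D(x)=\{u:\ \dist(u,x)<1,\ h(u)<h(x)\}
\]
is the lower half ball of $x$. Let $\ell(r)$ be the volume of the lens common to two unit balls at distance $r$. By the last condition in~\eqref{eq:slab}, it is the same in the cylinder as in $\R^d$. The lens is symmetric about the midpoint of the two centres, and for $r\le 2$ it lies in a ball of radius $\sqrt{1-r^2/4}$. Hence, with $r=\dist(x,y)$,
\begin{equation}\label{eq:lens}
|D(x)\cap D(y)|\le\frac{\ell(r)}2\ ,\qquad \ell(r)\le e^{-dr^2/8}\ .
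\end{equation}
The factor $\frac12$ in~\eqref{eq:lens} is the source of our gain.

\subsection{The growth process}

The process has a density parameter $\rho$, with $d\le\rho\le d\,(\hf_*+\frac1{100})$. We set
\begin{equation}\label{eq:par}
\begin{gathered}
K=d^{b+2}\ ,\qquad p=K^{-4}\ ,\qquad a=-\ln(1-p)\ ,\qquad \mu=\rho/p\ ,\qquad \epsilon=d^{-1/2}\ ,\\
r_0=\sqrt{40\ln K/d}\ ,\qquad \rho'=(1+\epsilon)\,a\mu\ ,\qquad M=e^{1+\rho'/2}\ .
\end{gathered}
\end{equation}
These choices ensure that
\begin{equation}\label{eq:par2}
a\le2K^{-4}\ ,\quad \mu\le K^5\ ,\quad \mu\,\ell(r_0)\le1\ ,\quad r_0<\tfrac12\ ,\quad \rho\le\rho'\le(1+2\epsilon)\rho\ .
\end{equation}

There are two species of particles, \emph{spheres} and \emph{auxiliary} particles. A particle $u$ acts on a higher position $x$ through the Boltzmann factor
\begin{equation}
f(u,x)=\begin{cases}
0 & \text{if $\dist(u,x)<1$ and $u$ is a sphere,}\\
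e^{a} & \text{if $\dist(u,x)<1$ and $u$ is auxiliary,}\\
1 & \text{if $\dist(u,x)\ge1$.}
\end{cases}
\end{equation}
An auxiliary particle thus creates a square well of depth $a$. If $u$ is a sphere with probability $p$, the average of $f$ is exactly $1$, because $(1-p)e^a=1$.

The process is the following.
\begin{enumerate}
\item Draw a Poisson process of \emph{proposals} in $\Omega$, of intensity $\mu M$. Independently label each proposal as a sphere with probability $p$, and as auxiliary otherwise.
\item Visit the proposals by increasing height. At a proposal $x$, compute $W(x)=\prod_u f(u,x)$, where $u$ runs over the particles kept so far. Set $\chi(x)=0$ if one of these particles is at distance less than $r_0$ from $x$, and $\chi(x)=1$ otherwise.
\item Whatever its label, keep $x$ with probability $w(x)/M$, where
\[
w(x)=\chi(x)\min\{W(x),M\}\ .
\]
The decision is made by comparing $w(x)/M$ with an independent uniform mark in $[0,1]$ attached to $x$.
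\end{enumerate}
Heights are almost surely distinct. Since $w(x)=0$ whenever $D(x)$ contains a kept sphere, the kept spheres form a packing.

\subsection{Two exact identities}

We also need runs in which a fixed finite set $P$ of labelled particles is \emph{pinned}. A pinned particle is kept unconditionally when the front reaches it. The other kept particles are called \emph{free}. We write $\E_P$ and $\PP_P$ for such a run, and $\omega$ for its final labelled configuration. For a region $A$, let $n(A)$ be the number of free particles in $A$, and let
\[
Z(A)=e^{a\,n(A)}\ \one[\text{$A$ contains no free sphere}]\ .
\]
The free particles contribute the factor $Z(D(x))$ to $W(x)$. A particle lying in $m\ge1$ of the sets $A_i$ is counted $m-1\le\binom m2$ times too often in $\prod_iZ(A_i)$. Therefore
\begin{equation}\label{eq:prod}
Z\Big(\bigcup_iA_i\Big)\le\prod_iZ(A_i)\le Z\Big(\bigcup_iA_i\Big)\exp\Big[a\sum_{i<j}n(A_i\cap A_j)\Big]\ .
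\end{equation}

\begin{lemma}[Neutrality]\label{lem:neutral}
For every $P$ and every fixed region $A$, one has $\E_PZ(A)=1$. This remains true if a free particle is counted in $Z(A)$ only when the configuration strictly below it satisfies some prescribed condition.
\end{lemma}

\begin{proof}
Condition on the positions and marks of the finitely many proposals, and reveal their labels by increasing height. Whether a proposal is kept and counted is decided before its label is revealed. If it is not counted, it multiplies $Z(A)$ by $1$. If it is, it multiplies $Z(A)$ by $0$ with probability $p$ and by $e^a$ with probability $1-p$. Every factor thus has conditional mean $1$.
\end{proof}

\begin{lemma}[Insertion formula]\label{lem:insert}
Let $F\ge0$ be measurable, and let $\mathbf y=(y_1,\dots,y_m)$ run over the ordered $m$-tuples of distinct free particles. Then
\begin{equation}
\E_P\sum_{\mathbf y}F(\mathbf y,\omega)=\mu^m\int_{\Omega^m}\dd\mathbf y\ \Big\langle\E_{P\cup\mathbf y}\Big[F(\mathbf y,\omega)\prod_{j=1}^mw(y_j)\Big]\Big\rangle\ ,
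\end{equation}
where $\langle\cdot\rangle$ is the average over independent labels of the $y_j$, each being a sphere with probability $p$.
\end{lemma}

\begin{proof}
By the multivariate Mecke formula~\cite[Theorem 4.4]{LP17}, the expectation of a sum over $m$-tuples of distinct proposals equals $(\mu M)^m$ times the integral over $\mathbf y$ of the expected summand, computed with $y_1,\dots,y_m$ added to the proposals. The added points receive independent labels and marks. Fix everything except their marks. By induction on the height, all the $y_j$ are kept if and only if each mark is at most the value of $w(y_j)/M$ in the run with $P\cup\mathbf y$ pinned, and in that case the two runs coincide. The pinned run does not depend on these marks, so integrating over them gives $\prod_jw(y_j)/M$.
\end{proof}

\section{Results}
\label{sec:results}

\begin{theorem}\label{thm}
Fix an integer $b\ge1$. For all sufficiently large $d$, and all $\f=\hf\,d\,2^{-d}$ with $1\le\hf\le\ln d+2\ln\ln d-\frac54$, the following hold.
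\begin{enumerate}
\item[(i)] There is a random packing of $\R^d$ of packing fraction $\f$, whose law is invariant under translations and rotations, such that
\[
g_k(x_1,\dots,x_k)=\big(1+O(d^{-2})\big)\prod_{i<j}\one\big[\|x_i-x_j\|\ge1\big]\ ,
\]
uniformly over $k\le d^b$ and almost all $x_1,\dots,x_k$.
\item[(ii)] The excess entropy of hard spheres satisfies $s^{\rm ex}(\f)\ge-\big(1+O(d^{-1/2})\big)\,2^d\f/2$.
\item[(iii)] With probability $1-O(1/d)$, the growth process in a suitable slab yields a periodic packing of packing fraction at least $\f$, using $\exp[\frac d2\hf+O(d)]$ operations.
\end{enumerate}
\end{theorem}

In (iii), an arithmetic operation on real numbers or a random draw counts as one operation. The proof first shows that no half lens is overcrowded. It then computes the correlation functions in a slab, from which the three statements follow.

\subsection{Absence of crowded regions}

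The following discretization is proven in Appendix~\ref{app:geo}.

\begin{lemma}\label{lem:net}
There is a family $\mathcal S$ of $e^{O(d\ln d)}$ regions with the following property. For all $x,y\in\Omega$, some $S\in\mathcal S$ contains $D(x)\cap D(y)$ and has volume $|S|\le|D(x)\cap D(y)|+1/\mu$.
\end{lemma}

We call a set of particles \emph{regular} if every $S\in\mathcal S$ contains at most $(1+\epsilon)\mu|S|+K$ of them. A subset of a regular set is regular. Let $n$ count the particles of a regular set, possibly with one extra particle added. By~\eqref{eq:lens} and Lemma~\ref{lem:net},
\[
n(D(x)\cap D(y))\le(1+\epsilon)\mu\,\ell(r)/2+K+3\ ,\qquad r=\dist(x,y)\ .
\]
Together with~\eqref{eq:par} and~\eqref{eq:par2}, this gives three bounds:
\begin{align}
a\,n(D(x)\cap D(y))&\le1+\rho'\ell(r)/2\ ,\label{eq:near}\\
n(D(x)\cap D(y))&\le2K\qquad\text{if }r\ge r_0\ ,\label{eq:far}\\
e^{a\,n(D(x))}&\le M\ .\label{eq:cap}
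\end{align}

Let $\mathcal R$ be the event that the set of all free particles is regular. We call a free particle \emph{early} if the free particles strictly below it form a regular set. On $\mathcal R$ all free particles are early. Outside $\mathcal R$, the early particles are those up to and including the first one that destroys regularity. In both cases they form a regular set with at most one extra particle.

\begin{lemma}\label{lem:reg}
If $P$ is empty or consists of spheres, then $\PP_P(\mathcal R^c)\le e^{-\epsilon K/3}$.
\end{lemma}

\begin{proof}
Fix $S\in\mathcal S$, and let $X_S$ be the number of ordered $K$-tuples of distinct early particles in $S$. Apply Lemma~\ref{lem:insert} with $m=K$, taking for $F$ the indicator that all $y_j$ lie in $S$ and are early in $\omega\setminus P$.

Consider an outcome of the run with $P\cup\mathbf y$ pinned in which $F\prod_jw(y_j)\ne0$. The factors $\chi$ force the $y_j$ to be at mutual distances at least $r_0$. The highest $y_j$ is early, so the free particles below it form a regular set. All the $D(y_j)$ lie below that point, and therefore~\eqref{eq:far} applies to each of their pairwise intersections. The pinned particles contribute at most $e^{aK}$ to each $W(y_j)$, because those of $P$ contribute factors $0$ or $1$. By~\eqref{eq:prod},
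\[
F\prod_jw(y_j)\le e^{aK^2+aK^3}\,Z\Big(\bigcup_jD(y_j)\Big)\le2\,Z\Big(\bigcup_jD(y_j)\Big)\ .
\]
Lemma~\ref{lem:neutral} now gives $\E_PX_S\le2(\mu|S|)^K$.

If $\mathcal R$ fails, some $S$ contains more than $(1+\epsilon)\mu|S|+K$ early particles, and then $X_S>[(1+\epsilon)\mu|S|]^K$. By Markov's inequality,
\[
\PP_P(\mathcal R^c)\le2\,\#\mathcal S\,(1+\epsilon)^{-K}\le e^{O(d\ln d)-\epsilon K/2}\ .
\]
The claim follows because $\epsilon K=d^{b+3/2}$.
\end{proof}

\subsection{Correlation functions}

The factor $\chi$ forbids two particles from using the same void. The loss it causes is controlled by the next estimate, also proven in Appendix~\ref{app:geo}. It is this estimate that determines $\hf_*$.

\begin{lemma}\label{lem:void}
One has $\displaystyle I:=\int_{\|y\|<r_0}e^{\rho'\ell(\|y\|)/2}\,\dd y\le e^{-d/200}$.
\end{lemma}

\begin{proposition}\label{prop}
Run the growth process, without pinning, in any slab satisfying~\eqref{eq:slab}. For $k\le d^b$ and almost all $x_1,\dots,x_k\in\Omega$ at mutual distances at least $1$, the $k$-point function of the spheres obeys
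\begin{equation}
\left|\frac{\rho^{(k)}(x_1,\dots,x_k)}{\rho^k}-1\right|\le\frac kK\ .
\end{equation}
\end{proposition}

\begin{proof}
Let $P$ consist of spheres at $x_1,\dots,x_k$, and let $U=\bigcup_iD(x_i)$. Since $p\mu=\rho$, Lemma~\ref{lem:insert} gives
\[
\rho^{(k)}(x_1,\dots,x_k)=\rho^k\,G\ ,\qquad G=\E_P\prod_iw(x_i)\ .
\]
The pinned spheres do not act on each other, so $W(x_i)=Z(D(x_i))$. By Lemma~\ref{lem:reg},
\[
\eta:=M^k\,\PP_P(\mathcal R^c)\le\exp\Big[O(d^{b+1}\ln d)-\tfrac13d^{b+3/2}\Big]\le\frac1{2K}\ .
\]

\emph{Upper bound.} On $\mathcal R$, Eqs.~\eqref{eq:prod} and~\eqref{eq:far} give $\prod_iw(x_i)\le e^{aKk^2}Z(U)$. Outside $\mathcal R$ the product is at most $M^k$. By Lemma~\ref{lem:neutral}, $G\le e^{aKk^2}+\eta\le1+k/K$.

\emph{Lower bound.} On $\mathcal R$ we have $W(x_i)\le M$ by~\eqref{eq:cap}, so $\prod_iw(x_i)\ge Z(U)\prod_i\chi(x_i)$ by~\eqref{eq:prod}. Hence
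\begin{equation}\label{eq:lower}
G\ge\E_P\big[Z(U)\one_{\mathcal R}\big]-\sum_{i=1}^k\E_P\big[Z(U)\one_{\mathcal R}\,(1-\chi(x_i))\big]\ .
\end{equation}
Let $Z^{\rm e}(U)$ be defined as $Z(U)$, but counting only early particles. It has mean $1$ by Lemma~\ref{lem:neutral}, it equals $Z(U)$ on $\mathcal R$, and it never exceeds $M^k$ by~\eqref{eq:cap}. The first term of~\eqref{eq:lower} is therefore at least $1-\eta$.

In the $i$-th term of the sum, we bound $1-\chi(x_i)$ by the number of free particles $y\in D(x_i)$ with $r=\dist(y,x_i)<r_0$, and we apply Lemma~\ref{lem:insert} with $m=1$. Such a $y$ lies in $U$. It contributes to $Z(U)$ a factor $0$ if it is a sphere, and a factor $e^a$ if it is auxiliary. The latter cancels the probability $1-p$ of that label. Moreover $w(y)\le Z(D(y))$, and removing $y$ from the free particles preserves regularity. The term is thus at most
\[
\mu\int_{y\in\Omega\cap D(x_i),\ r<r_0}\dd y\ \E_{P\cup y}\big[Z(U)\,Z(D(y))\,\one_{\mathcal R}\big]\ ,
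\]
where $y$ is pinned as an auxiliary particle, and $Z$ and $\mathcal R$ now refer to the free particles of this new run.

For $j\ne i$ we have $\dist(y,x_j)\ge1-r_0\ge r_0$. On $\mathcal R$, we use~\eqref{eq:near} for $x_i$ and~\eqref{eq:far} for the other $x_j$ to obtain
\[
a\,n(U\cap D(y))\le1+\rho'\ell(r)/2+2aKk\le2+\rho'\ell(r)/2\ .
\]
By~\eqref{eq:prod}, $Z(U)Z(D(y))\one_{\mathcal R}\le e^{2+\rho'\ell(r)/2}\,Z(U\cup D(y))$, and the last factor has mean $1$. By Lemma~\ref{lem:void}, the $i$-th term is at most
\[
e^2\mu I\le e^2K^5e^{-d/200}\le\frac1{2K}\ .
\]
Altogether $G\ge1-\eta-k/(2K)\ge1-k/K$.
\end{proof}

The cases $k=1,2$ also control the number $N_A$ of spheres in a region $A\subset\Omega$ with $\rho|A|\ge K$. They give $\E N_A=\rho|A|(1+O(1/K))$ and $\E N_A(N_A-1)\le(\rho|A|)^2(1+2/K)$. The variance of $N_A$ is then $O((\rho|A|)^2/K)$, and Chebyshev's inequality yields
\begin{equation}\label{eq:conc}
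\PP\big[N_A<(1-1/d)\,\rho|A|\big]=O(d^2/K)=O(1/d)\ .
\end{equation}

\subsection{Packings of the whole space}

We now prove Theorem~\ref{thm}. Write $\rho_0=2^d\f$ and run the process with $\rho=(1+2/d)\rho_0$, which lies in the allowed range. Note that $(1-1/d)\rho\ge(1+\frac1{2d})\rho_0$.

\begin{proof}[Proof of (i)]
Take $L=dK$ and $\Gamma=(L+1)\Z^{d-1}$. The unit ball contains a cube of side $2/\sqrt d$, so $\ln|\Omega|=O(d\ln d)$ and~\eqref{eq:slab} holds. Retain the spheres in the cube $C=[0,L]^d$. Two points of $C$ are at distance at least $1$ in $\Omega$ exactly when they are so in $\R^d$.

Place independent samples in the translates of $C$ by $(L+1)\Z^d$. These cubes are separated by corridors of width $1$, so the union is a packing. Apply a uniform random translation modulo $(L+1)\Z^d$, followed by a uniform random rotation. The resulting law has the required invariance.

Let $x_1,\dots,x_k$ be at mutual distances at least $1$. The probability that one of them falls in a corridor is at most $kd/(L+1)\le k/K$. When none does, the $k$-point function, conditioned on the translation and rotation, is a product over cubes. By Proposition~\ref{prop} it lies between $(1-k/K)\rho^k$ and $e^{k/K}\rho^k$. Hence $\rho^{(k)}=\rho^k(1+O(k/K))$. In particular $\rho^{(1)}\ge\rho_0$, and $g_k=1+O(k/K)=1+O(d^{-2})$.

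Finally, retain each sphere independently with probability $\rho_0/\rho^{(1)}$. This sets the packing fraction to $\f$ and leaves every $g_k$ unchanged.
\end{proof}

\begin{proof}[Proof of (ii)]
Use the same cube $C$, and let $C'$ be a cube of side $L+1$, so that $|C'|\le(1+2/K)|C|$. Set $m=\lceil(1+\frac1{4d})\rho_0|C'|\rceil$. By~\eqref{eq:conc}, $C$ contains at least $m$ spheres with probability at least $\frac12$.

Let $Q_j$ be the volume of the set of packings of $j$ points in $C$, divided by $j!$. The proposals labelled as spheres form a Poisson process of intensity $\rho M$. The expected number of its $j$-element subsets that lie in $C$ and form a packing is $(\rho M)^jQ_j$. For $j\le m$, such a subset exists with probability at least $\frac12$. Therefore
\[
Q_j\ge\tfrac12(\rho M)^{-j}\qquad(0\le j\le m)\ .
\]

As $N\to\infty$, a cube of volume $N/\rho_0$ contains $q\sim N/(\rho_0|C'|)$ translates of $C'$ arranged in a grid. For large $N$ we have $q\le N\le qm$, so we can write $N=j_1+\dots+j_q$ with all $j_i\le m$. Placing $j_i$ spheres in the copy of $C$ inside the $i$-th translate, and using $N!\ge(N/e)^N$, we get
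\[
P_N\ge N!\,\Big(\frac{\rho_0}N\Big)^N\prod_{i=1}^qQ_{j_i}\ge\Big(\frac{\rho_0}{2e\rho M}\Big)^N\ .
\]
Thus $s^{\rm ex}\ge-\ln M-O(1)=-(1+O(d^{-1/2}))\rho_0/2$, by~\eqref{eq:par2}.
\end{proof}

\begin{proof}[Proof of (iii)]
Take $L=K$. Appendix~\ref{app:algo} provides, with probability at least $1-e^{-d}$, a lattice $\Gamma$ for which~\eqref{eq:slab} holds and $|\Omega|=e^{O(d)}$. For this lattice, a distance can be compared with $1$ and with $r_0$ in $e^{O(d)}$ operations.

Repeat the spheres of $\Omega$ periodically, with periods $\Gamma$ horizontally and $L+1$ vertically. This is a packing of $\R^d$. The slab contains $\lfloor L/2\rfloor$ disjoint unit balls, so~\eqref{eq:conc} applies to $A=\Omega$. With probability $1-O(1/d)$, the number density is at least $(1+\frac1{2d})\rho_0L/(L+1)\ge\rho_0$.

The expected number of proposals is $\mu M|\Omega|$. A proposal is kept independently of its own label, so the expected number of kept particles is $\E N_\Omega/p\le2\mu|\Omega|$. With probability $1-O(1/d)$, neither number exceeds $d$ times its mean. Sorting the proposals, and comparing each one with the particles kept before it, then takes
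\[
M\,e^{O(d)}=\exp\Big[\frac d2\hf+O(d)\Big]
\]
operations.
\end{proof}

\section{Discussion}
\label{sec:discussion}

\subsection{Summary of our results}

Ordering the insertions by height halves the excluded volume seen by each new sphere. The auxiliary attraction makes the insertion rate a martingale, which lets us follow the growth until the voids are nearly exhausted. The outcome is the following rigorous statement.

\medskip
{\it Disordered sphere packings of packing fraction $(\ln d+2\ln\ln d-\frac54)\,d\,2^{-d}$ can be generated in a time $\exp[\frac d2\ln d+d\ln\ln d+O(d)]$. Up to this density, the entropy of hard spheres is at least the liquid value~\eqref{eq:liq}, to leading order.}
\medskip

Disorder here means the factorization of correlations in Theorem~\ref{thm}(i). By Proposition~\ref{prop}, it also holds within the cell produced by the algorithm. This is a stringent local test. A lattice, or a polycrystal cut from one, fails it even after averaging over rotations, because its four-point function has a singular part carried by parallelograms.

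\subsection{Comparison with related results}

First, the density of~\cite{MSSZ18} is improved by a factor of order $\ln d$. The time estimated there for $\hf\approx7$ is $\exp\{\frac d2[\ln d-\ln(\pi e/2)]\}$. By Theorem~\ref{thm}(iii), this same time suffices to reach $\hf=\ln d-O(1)$, while $\hf=7$ requires only $e^{O(d)}$ operations. Our process is irreversible and its interaction acts only upwards, so it does not change the equilibrium dynamical transition computed in~\cite{MSSZ18}.

Second, the density of~\cite{CJMS23} is doubled. We thereby pass the dynamical threshold of~\cite{IZ26}, and prove the existence half of the prediction of~\cite{PZ10}. That prediction concerns the leading order, so our positive term $2\ln\ln d$ does not conflict with it. Its other half, that no disordered packing is denser at leading order, remains a replica result. If it is correct, our leading constant is optimal.

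Third, compared with~\cite{JJP19}, the entropy bound gains the factor $\frac12$ of Eq.~\eqref{eq:liq}, and its range grows from $\hf\simeq0.144$ to $\hf_*$.

Finally, the lattices of~\cite{Kl25,AGZ26,GGS26} are denser than our packings by a factor of order at least $d/\ln d$. Theorem~\ref{thm} improves the best bound for disordered packings, and not the best bound for unrestricted ones. It is also purely asymptotic: we have not estimated the dimension from which it applies.

\subsection{Perspectives}

\begin{enumerate}
\item The constant $\frac54$ comes from $\ln(8\pi)-2\simeq1.224$ in Lemma~\ref{lem:void}, which uses the mean volume of a void. An additional potential of range $1/d$ between the spheres, as in~\cite{MSSZ18}, might improve it.
\item It would be valuable to prove that factorization of correlations, to a sufficient order and precision, forces $\hf\le(1+o(1))\ln d$. This would give glass close packing a rigorous meaning.
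\item The auxiliary particles are essential to our proof, but perhaps not to the phenomenon. We do not know whether plain sequential addition behind a moving front reaches the same density.
\end{enumerate}

\appendix

\section{The algorithm}
\label{app:algo}

A cubic cell has volume at least $d^{d/2}e^{-O(d)}$ in our units, which would spoil the running time. We use instead a standard random congruence lattice.
\begin{enumerate}
\item Find a prime $q\in[e^{18d},2e^{18d}]$ by trial division. Draw $c$ uniformly in $(\Z/q\Z)^{d-1}$ and set
\[
\Gamma=\big\{z/\sqrt d:\ z\in\Z^{d-1},\ c\cdot z\equiv0\bmod q\big\}\ .
\]
The number of integer vectors with $\|z\|^2\le16d$ is at most $e^{16d}(\sum_{j\in\Z}e^{-j^2})^d\le e^{17d}$. Each nonzero one is nonzero modulo $q$, and so satisfies the congruence with probability $1/q$. With probability at least $1-e^{-d}$, all nonzero vectors of $\Gamma$ are therefore longer than $4$.

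The Euclidean covolume of $\Gamma$ is at most $q\,d^{-(d-1)/2}$, and the unit ball has Euclidean volume at least $(2/\sqrt d)^d$. Hence $|\Omega|\le Lq\sqrt d=e^{O(d)}$.

\item Draw the horizontal coordinates of each proposal uniformly in $[0,q/\sqrt d)^{d-1}$. Since $\Gamma\supset(q/\sqrt d)\Z^{d-1}$, they are uniform on the torus.

\item To test two points with horizontal difference $v$, minimize $\sum_i(v_i-z_i/\sqrt d)^2$ subject to $c\cdot z\equiv0$. Only distances below $1$ matter, so each $z_i$ can be restricted to the at most $2\sqrt d+1$ integers within $\sqrt d$ of $\sqrt d\,v_i$. Treat the coordinates one by one, storing the smallest partial sum for each residue of $c_1z_1+\dots+c_iz_i$. This takes $O(d^{3/2}q)=e^{O(d)}$ operations.
\end{enumerate}

\section{Geometric estimates}
\label{app:geo}

One coordinate $X$ of a uniform point in the unit ball has density $c_d(1-s^2)^{(d-1)/2}$ on $[-1,1]$. In terms of Euler's function, $c_d=\Gamma(\frac d2+1)/[\sqrt\pi\,\Gamma(\frac{d+1}2)]$, and log-convexity gives
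\[
\sqrt{\frac d{2\pi}}\le c_d\le\sqrt{\frac{d+1}{2\pi}}\ .
\]

\begin{proof}[Proof of Lemma~\ref{lem:net}]
Let $\delta=1/(12d\mu)$, and let $\mathcal N$ be a maximal $\delta$-separated subset of $\Omega$. Comparing volumes gives $\#\mathcal N\le2|\Omega|(2/\delta)^d=e^{O(d\ln d)}$. For $x'\in\mathcal N$ put
\[
D^+(x')=\{u:\ \dist(u,x')<1+\delta,\ h(u)<h(x')+\delta\}\ ,
\]
and let $\mathcal S$ consist of the sets $D^+(x')\cap D^+(y')$ with $x',y'\in\mathcal N$.

Every $x\in\Omega$ is within $\delta$ of some $x'\in\mathcal N$, and then $D(x)\subset D^+(x')$. The difference $D^+(x')\setminus D(x)$ is covered by the shell $1\le\dist(u,x)<1+2\delta$ and by a horizontal slice of the unit ball of thickness $2\delta$. Its volume is at most
\[
(1+2\delta)^d-1+2\delta c_d\le6d\delta=\frac1{2\mu}\ .
\]
Applying this to both $x$ and $y$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:void}]
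By~\eqref{eq:par2} we have $\rho'\le d\,t$, where
\[
t=(1+2\epsilon)\big(\hf_*+\tfrac1{100}\big)=\ln d+2\ln\ln d-1.24+o(1)\ .
\]
In particular $t\ge\ln d$. In polar coordinates, $I\le d\int_0^{r_0}e^{d\,t\,\ell(r)/2}\,r^{d-1}\,\dd r$. We split this integral at $r_1=1/(10\sqrt d)$ into $I_1+I_2$.

The lens consists of two caps, so $1-\ell(r)=\PP(|X|<r/2)$. For $r\le r_1$ this gives
\begin{equation}\label{eq:slope}
1-\ell(r)\ge c_d\,r\,\Big(1-\frac{d\,r^2}8\Big)\ge\kappa\,r\sqrt{\frac d{2\pi}}\ ,\qquad\kappa=\frac{799}{800}\ .
\end{equation}
Setting $\beta=\kappa\,d\,t\sqrt{d/(8\pi)}$, we obtain
\[
I_1\le e^{d\,t/2}\,d\int_0^\infty e^{-\beta r}r^{d-1}\,\dd r=e^{d\,t/2}\,\frac{d!}{\beta^d}\ .
\]
By Stirling's formula,
\begin{align*}
\frac2d\ln I_1&\le t-\ln d-2\ln t+\ln(8\pi)-2-2\ln\kappa+o(1)\\
&\le-1.24+1.2242+0.0026+o(1)<-0.012\ .
\end{align*}

For $r\ge r_1$, Eq.~\eqref{eq:slope} and the monotonicity of $\ell$ give $\ell(r)\le\frac{29}{30}$. Hence $I_2\le r_0^d\,e^{29\,d\,t/60}$, and
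\[
\frac2d\ln I_2\le-\frac{\ln d}{30}+O(\ln\ln d)\longrightarrow-\infty\ .
\]
For large $d$ we conclude that $I\le e^{-0.006\,d}+e^{-d}\le e^{-d/200}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{MKZ16} T.~Maimbourg, J.~Kurchan and F.~Zamponi, \emph{Solution of the dynamics of liquids in the large-dimensional limit}, Phys. Rev. Lett. \textbf{116}, 015902 (2016).

\bibitem{MSSZ18} T.~Maimbourg, M.~Sellitto, G.~Semerjian and F.~Zamponi, \emph{Generating dense packings of hard spheres by soft interaction design}, SciPost Phys. \textbf{4}, 039 (2018), arXiv:1802.05349.

\bibitem{CJMS23} M.~Campos, M.~Jenssen, M.~Michelen and J.~Sahasrabudhe, \emph{A new lower bound for sphere packing}, arXiv:2312.10026.

\bibitem{PZ10} G.~Parisi and F.~Zamponi, \emph{Mean-field theory of hard sphere glasses and jamming}, Rev. Mod. Phys. \textbf{82}, 789 (2010).

\bibitem{Ve13} A.~Venkatesh, \emph{A note on sphere packings in high dimension}, Int. Math. Res. Not. \textbf{2013}, 1628 (2013).

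\bibitem{Mo17} P.~Moustrou, \emph{On the density of cyclotomic lattices constructed from codes}, Int. J. Number Theory \textbf{13}, 1261 (2017).

\bibitem{Kl25} B.~Klartag, \emph{Lattice packing of spheres in high dimensions using a stochastically evolving ellipsoid}, arXiv:2504.05042.

\bibitem{AGZ26} E.~B.~Abuya, N.~Gargava and Y.~Zhao, \emph{Stochastically evolving ellipsoids with symmetries}, arXiv:2606.05105.

\bibitem{GGS26} N.~Gargava, M.~Gr\"obner and M.~Simkin, \emph{A cyclotomic gluing construction for lattice sphere packings}, arXiv:2610.12619.

\bibitem{JJP19} M.~Jenssen, F.~Joos and W.~Perkins, \emph{On the hard sphere model and sphere packings in high dimensions}, Forum Math. Sigma \textbf{7}, e1 (2019).

\bibitem{RV17} M.~Rahman and B.~Vir\'ag, \emph{Local algorithms for independent sets are half-optimal}, Ann. Probab. \textbf{45}, 1543 (2017).

\bibitem{Ma25} A.~Martinsson, \emph{Triangle-free $d$-degenerate graphs have small fractional chromatic number}, arXiv:2501.18238.

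\bibitem{BFSSZ26} D.~Brada\v{c}, J.~Fox, R.~Steiner, B.~Sudakov and S.~Zhang, \emph{Coloring small locally sparse degenerate graphs and related problems}, arXiv:2601.15245.

\bibitem{Dh26} A.~Dhawan, \emph{Fractional coloring via entropy}, arXiv:2603.17730.

\bibitem{ADN26} P.~Allen, A.~Dhawan and J.~A.~Noel, \emph{Sharp bounds for the fractional chromatic number of high-girth $d$-degenerate graphs}, arXiv:2607.26271.

\bibitem{FRW85} H.~L.~Frisch, N.~Rivier and D.~Wyler, \emph{Classical hard-sphere fluid in infinitely many dimensions}, Phys. Rev. Lett. \textbf{54}, 2061 (1985).

\bibitem{IZ26} H.~Ikeda and F.~Zamponi, \emph{High-dimensional theory of the glass transition revisited: hopping and local defects}, arXiv:2607.26793.

\bibitem{TS06} S.~Torquato and F.~H.~Stillinger, \emph{New conjectural lower bounds on the optimal density of sphere packings}, Exp. Math. \textbf{15}, 307 (2006).

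\bibitem{Be72} C.~H.~Bennett, \emph{Serially deposited amorphous aggregates of hard spheres}, J. Appl. Phys. \textbf{43}, 2727 (1972).

\bibitem{Sw07} S.~F.~Swallen et al., \emph{Organic glasses with exceptional thermodynamic and kinetic stability}, Science \textbf{315}, 353 (2007).

\bibitem{KRU11} S.~Kudekar, T.~Richardson and R.~Urbanke, \emph{Threshold saturation via spatial coupling: why convolutional LDPC ensembles perform so well over the BEC}, IEEE Trans. Inf. Theory \textbf{57}, 803 (2011).

\bibitem{AHMU16} D.~Achlioptas, S.~H.~Hassani, N.~Macris and R.~Urbanke, \emph{Bounds for random constraint satisfaction problems via spatial coupling}, Proc. 27th ACM--SIAM Symposium on Discrete Algorithms (2016).

\bibitem{LP17} G.~Last and M.~Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press (2017).

\end{thebibliography}

\end{document}
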